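\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\gr}{{\rm Gr}(E)}
\newcommand{\str}{\mathcal{O}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\baselineskip=15pt

\title[Exact Seshadri constants on Grassmann bundles]{Exact Seshadri constants on
Grassmann bundles over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

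\subjclass[2020]{14C20, 14H60, 14M15}

\keywords{Seshadri constant, Grassmann bundle, Harder--Narasimhan type,
elementary transformation, degeneration.}


\begin{abstract}
Let $E$ be a vector bundle on a smooth complex projective curve $X$, and let $\gr$ be
its Grassmann bundle of rank $r$ quotients. If $r$ is the rank of a quotient of $E$ by
a term of the Harder--Narasimhan filtration, we compute the Seshadri constant of every
ample line bundle at every point of $\gr$. This removes the numerical hypotheses from
the theorems of Biswas, Hanumanthu, Nagaraj and Newstead. We then allow any $r$ and
any Harder--Narasimhan type, including the semistable one. For very general $(X,E)$ of
genus above an explicit bound, the Seshadri constant at any number of very general
points is the smaller of the degree on a line and the volume bound.
\end{abstract}

\maketitle

\section{Introduction}\label{se1}

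The Seshadri constants of Demailly \cite{D} measure the local positivity of a line
bundle. Let $L$ be an ample class on a smooth complex projective variety $M$, and let
$x_1,\ldots,x_s$ be distinct points of $M$. One puts
$$
\varepsilon(L,x_1,\ldots,x_s)\,:=\,\inf_C\frac{L\cdot C}{\sum_i \mult_{x_i}C}\, ,
$$
where $C$ runs over the irreducible curves through at least one of the points. We
write $\varepsilon(L,s)$ for the supremum of these numbers over all $s$-tuples. It
satisfies the volume bound $\varepsilon(L,s)^{\dim M}\le L^{\dim M}/s$; see
\cite[Chapter 5]{La}.

For a long time few cases of equality were known. Nagata's conjecture has now been
proved by OpenAI \cite{O1}, and by \cite{O2,O3} the volume bound is attained on every
polarized variety of dimension at least two once $s$ is large. According to
\cite[Theorem 1]{LU2}, it is enough that $s>(2q)^{\dim M}L^{\dim M}$ if $qL$ is very
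ample and $M$ is not a projective space. These theorems do not reach small $s$, and in
particular not $s=1$. For surfaces with maximal, irrational one-point constants, see
\cite{LU1,R}.

Now let $E$ be a vector bundle of rank $n$ on a smooth connected complex projective
curve $X$. Fix $1\le r<n$, and let $\gr$ be the bundle of $r$-dimensional quotients of
the fibers of $E$. Its ample classes are $L=a\cL+b\cM$ with $a,b>0$. Here $\cL$ is the
class of a fiber, and $\cM$ is the other generator of the nef cone, scaled to have
degree one on the lines in the fibers.

Biswas, Hanumanthu, Nagaraj and Newstead \cite{BHNN} treat the case where $E$ is not
semistable and $r$ is the rank of the quotient of $E$ by a term of its
Harder--Narasimhan filtration. That quotient gives a section $\Gamma\subset\gr$.
Assuming a lower bound on the gap between two consecutive slopes, they prove
\cite[Theorem 3.3]{BHNN} that
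\begin{equation}\label{i1}
\varepsilon(L,x)=b\ \text{ for } x\notin\Gamma,\qquad
\varepsilon(L,x)=\min\{a,b\}\ \text{ for } x\in\Gamma .
\end{equation}
Under a rank and divisibility condition instead, they obtain \eqref{i1} on $\Gamma$ and
outside a divisor \cite[Theorem 3.1]{BHNN}. Hanumanthu and Pine \cite{HP} extend the
latter result to flag bundles and ask whether the condition is needed. The case
$X=\proj^1$ is treated in \cite[Section 5]{GHS}. For ruled surfaces see \cite{F}, and
for fiber products of projective bundles see \cite{KM}.

We prove two main results. Theorem \ref{main1} says that \eqref{i1} holds with no
numerical hypothesis. It is proved for flag bundles, and so it also answers the
question in \cite{HP}.

Theorem \ref{main2} drops the restriction on $r$ and the instability of $E$, and allows
any number of points. Let $N=r(n-r)$ and $D$ be the dimension and the Pl\"ucker degree
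of the Grassmannian. Fix any Harder--Narasimhan type and any genus $g\ge (N+1)D+N$. We
show that for a very general pair $(X,E)$ with these invariants,
\begin{equation}\label{i2}
\varepsilon(L,s)\,=\,\min\Big\{\,b,\ \big(L^{N+1}/s\big)^{1/(N+1)}\Big\}
\end{equation}
for every ample $L$ and every $s\ge 1$. Thus the volume bound is attained exactly when
$s\ge L^{N+1}/b^{N+1}$, and $\varepsilon(L,1)$ can be irrational. Formula \eqref{i2}
fails for special bundles, and it fails in genus zero and one. We have not been able to
decide whether it holds for all $g\ge2$ (Remark \ref{sharp}).

The first theorem follows from one elementary transformation of a subbundle of
$\bigwedge^rE$. For the second we build a curve by attaching components to a projective
line, much as in the theory of limit linear series \cite{EH}. On the line we use the
Hodge degeneration of the Grassmannian; for earlier uses of degenerations in problems
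of this kind see \cite{I,K}. The computation on the elliptic components adapts the main
idea of \cite{O1}, as explained in \cite{T}: theta functions degenerate to the
monomials of a triangle whose shear can be chosen freely. The device of reshaping a
simplex two coordinates at a time comes from \cite{O3}.

Section \ref{se2} contains the facts on $\gr$ that we need. Section \ref{se3} carries
out the degenerations. The main theorems are proved in Section \ref{se4}, and Section
\ref{se5} gives examples.

\section{Grassmann bundles and elementary transformations}\label{se2}

\subsection{Nef cone and top self-intersection}

Let
$$
0=E_0\subset E_1\subset\cdots\subset E_d=E
$$
be the Harder--Narasimhan filtration, where $d=1$ is allowed, and put
$F_i=E_i/E_{i-1}$. The \emph{type} of $E$ is the sequence $\mu_1\ge\cdots\ge\mu_n$ in
which the slope $\mu(F_i)$ occurs $\rank F_i$ times. Put
$$
\theta=\mu_{n-r+1}+\cdots+\mu_n,\qquad \zeta=\mu_1+\cdots+\mu_r .
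$$
The least slope in the type of a bundle $U$ is denoted by $\mu_{\min}(U)$. Over $\CC$,
semistability is preserved by tensor products, exterior powers and pullback by finite
maps of smooth curves.

Let $f:\gr\to X$ be the projection and $\str(1)$ the determinant of the universal
quotient. By \cite[Proposition 4.1]{BP}, the nef cone of $\gr$ is spanned by the fiber
class $\cL$ and the rational class $\cM=[\str(1)]-\theta\cL$.

Let $G$ be the Grassmannian of $r$-dimensional quotients of $\CC^n$, and put
$R_k=H^0(G,\str(k))$. Then $f_*\str(k)$ is the bundle associated to $E$ by the
representation $R_k$ of ${\rm GL}_n$. The space $R_1=\bigwedge^r\CC^n$ has as a basis
the Pl\"ucker coordinates $p_I$, where $I$ runs over the $r$-element subsets of
$\{1,\ldots,n\}$. Order these subsets by comparing their increasing enumerations term
by term. For a maximal chain $\sigma$, let $\proj_\sigma$ be the linear space on which
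$p_I=0$ for all $I\notin\sigma$. The following is classical.

\begin{proposition}[{\cite{DEP}, \cite[Section 3.1]{S}}]\label{hodge}
There are $D$ maximal chains, each with $N+1$ elements. The monomials of degree $k$ in
the $p_I$ that are supported on a chain form a basis of $R_k$. There is a flat family
of subschemes $G_t$ of the Pl\"ucker space, $t\in\CC$, such that $G_0$ is the reduced
union of the $\proj_\sigma$, and $G_t$ for $t\neq0$ is obtained from $G$ by rescaling
the coordinates $p_I$.
\end{proposition}

Let $\Sigma$ be the set of pairs $(\sigma,I)$ with $\sigma$ a maximal chain and
$I\in\sigma$. It has $(N+1)D$ elements. Given a rational number $a>0$, put
\begin{equation}\label{psi}
\psi_I\,=\,a-\theta+\sum_{i\in I}\mu_i\ \ge\ a .
\end{equation}
Let $R_k^\nu\subset R_k$ be the span of the monomials $p_{I_1}\cdots p_{I_k}$ with
$\sum_j\psi_{I_j}=\nu$. This sum depends only on the weight of the monomial under the
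diagonal torus, so $R_k=\bigoplus_\nu R_k^\nu$.

\begin{lemma}\label{volume}
For $L=a\cL+\cM$ we have
$$
L^{N+1}\,=\,(N+1)D\,\big(a-\theta+r\mu(E)\big)\,=\sum_{(\sigma,I)\in\Sigma}\psi_I .
$$
\end{lemma}

\begin{proof}
By symmetry, the average torus weight of $R_k$ is $\frac{kr}{n}(1,\ldots,1)$. So for
sufficiently divisible $k$,
$$
\deg f_*(kL)\,=\,k\big(a-\theta+r\mu(E)\big)\dim R_k\,=\,\sum_\nu\nu\dim R_k^\nu .
$$
By Riemann--Roch the left side is $L^{N+1}k^{N+1}/(N+1)!+O(k^N)$. Since
$\dim R_k=Dk^N/N!+O(k^{N-1})$, the first equality follows.

Now compute the right side with the basis in Proposition \ref{hodge}. Each maximal
chain supports $k^N/N!+O(k^{N-1})$ monomials, in which each of its variables has
average exponent $k/(N+1)$. Only $O(k^{N-1})$ monomials are supported on more than one
maximal chain. This gives the second equality.
\end{proof}

\subsection{Bound on the multiplicity of a curve}

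Let $\varphi$ be a nonconstant morphism from a smooth connected projective curve $C$ to
a variety. For a point $x$ of that variety, let $m_x(\varphi)$ be the degree of the
subscheme $\varphi^{-1}(x)$. If $\varphi$ is the normalization of its image, then
$m_x(\varphi)=\mult_x\varphi(C)$.

\begin{lemma}\label{hecke}
Let $c$ be an integer and $U\subset\bigwedge^rE$ a subbundle with $\mu_{\min}(U)>c$.
Let $\varphi:C\to\gr$ be such that $f\varphi$ is surjective and the natural map
$(f\varphi)^*U\to\varphi^*\str(1)$ is nonzero. Then for every $x\in\gr$,
$$
\deg\varphi^*\str(1)-c\deg(f\varphi)\ \ge\ m_x(\varphi).
$$
\end{lemma}

\begin{proof}
Evaluation at $x$ maps $U$ to a skyscraper sheaf of length one at $f(x)$. Let $U'$ be
the kernel. Take a proper subbundle $S'\subset U'$, and let $S$ be its saturation in
$U$. The integer $\deg(U/S)$ is larger than the integer $c\rank(U/S)$. Hence
$$
\deg(U'/S')\ \ge\ \deg(U/S)-1\ \ge\ c\rank(U'/S').
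$$
Thus $\mu_{\min}(U')\ge c$, and so $\mu_{\min}((f\varphi)^*U')\ge c\deg(f\varphi)$.

The map $f^*U'\to\str(1)$ vanishes at $x$. It therefore induces a map
$$
(f\varphi)^*U'\,\longrightarrow\,\varphi^*\str(1)\otimes\str_C(-\varphi^{-1}(x)).
$$
This map is nonzero, because $U'=U$ away from $f(x)$. So its target has degree at least
$c\deg(f\varphi)$.
\end{proof}

\begin{proposition}\label{mult}
Suppose that $r=\rank(E/E_j)$ with $0<j<d$, and let $\Gamma\subset\gr$ be the section
given by $E/E_j$. If $\varphi:C\to\gr$ is nonconstant and $\varphi(C)\ne\Gamma$, then
$\deg\varphi^*\cM\ge m_x(\varphi)$ for every $x\in\gr$.
\end{proposition}

\begin{proof}
If $\varphi(C)$ lies in a fiber, pull back a Pl\"ucker hyperplane that contains $x$ and
does not contain $\varphi(C)$.

Otherwise let $U$ be the kernel of $\bigwedge^rE\to\det(E/E_j)$. The bundle
$\bigwedge^rE$ is filtered with the semistable graded pieces
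$\bigotimes_i\bigwedge^{r_i}F_i$, where $\sum r_i=r$. The last piece is $\det(E/E_j)$,
of degree $\theta\in\ZZ$, and all the others have larger slope. So
$\mu_{\min}(U)>\theta$. As the Pl\"ucker map is injective, $f^*U\to\str(1)$ vanishes
only on $\Gamma$. Now apply Lemma \ref{hecke} with $c=\theta$.
\end{proof}

\section{Degenerations of the base curve}\label{se3}

In this section we fix a type $(\mu_1,\ldots,\mu_n)$, a rational number $a>0$ and an
integer $k>N+1$. We write $V=R_k$ and $K=k-N-1$. The curve and the bundle will vary.
The filtration $E_\bullet$ will have the ranks prescribed by the type, but it need not
be the Harder--Narasimhan filtration.

\subsection{Lattices and gluing}

The open set $\Omega=\{p_{\{1,\ldots,r\}}\ne0\}\subset G$ is the space of
$r\times(n-r)$ matrices. Call its coordinates $y_1,\ldots,y_N$. Division by
$p_{\{1,\ldots,r\}}^k$ identifies $V$ with the span in $\CC[y]$ of the products of $k$
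minors, the empty minor being $1$. So $V=\bigoplus_jV_j$ is graded by the degree in
$y$, and
\begin{equation}\label{low}
V \text{ contains every polynomial of degree at most } k .
\end{equation}

Let $H$ be the product of $\CC^*$ and the stabilizer in ${\rm GL}_n$ of the standard
flag with the prescribed ranks. It acts on $V$, with $\CC^*$ acting by scalars. The
translations $P(y)\mapsto P(y+y_0)$ and the homotheties $P(y)\mapsto P(cy)$ are given
by upper triangular matrices, so they come from $H$. An $H$-bundle on a curve is a
filtered bundle $E_\bullet$ together with a line bundle $A$. The bundle associated to
it by $V$ is
$$
\cV=f_*\str(k)\otimes A .
$$

A \emph{framed point} is a point of the curve with a local holomorphic coordinate $z$
centered there and a local holomorphic trivialization of the $H$-bundle. A
\emph{lattice} is a subspace $\Lambda=\bigoplus_ez^e\Lambda_e$ of $V[z,z^{-1}]$, where
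the $\Lambda_e\subset V$ increase with $e$, are zero for $e\ll0$ and equal $V$ for
$e\gg0$. A lattice at a framed point modifies $\cV$ there: the new local sections are
the meromorphic germs $\sum z^ev_e$ with $v_e\in\Lambda_e$.

A \emph{datum} consists of a smooth connected projective curve, an $H$-bundle, and
lattices at finitely many distinct framed points. Its \emph{degrees} are the degrees of
the $E_i/E_{i-1}$ and of $A$. Its \emph{bundle} is the modification $\cW$ of $\cV$ by
all the lattices. The datum is \emph{nonspecial} if $H^1(\cW)=0$.

For positive rational numbers $w=(w_0,\ldots,w_N)$ and real $T$, define the lattices
\begin{gather*}
J(w;T)=V[z]\cap{\rm span}\Big\{z^ey^\beta\ :\ w_0e+\sum_{i=1}^Nw_i\beta_i\ge T\Big\},\\
J_v(T)=J(1/v,1,\ldots,1;T).
\end{gather*}
Thus $J_v(T)$ is spanned by the spaces $z^eV_j$ with $e\ge v(T-j)_+$, where
$c_+=\max\{c,0\}$. The lattice $J_1(T)$ imposes multiplicity at least $T$ at a point of
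$\gr$. Our goal is a nonspecial datum with $s$ lattices of this last kind.

Take a datum $\cD_2$ on a curve $X_2$, with bundle $\cW_2$. Let $p_1',\ldots,p_h'$ be
further framed points, with coordinates $z_i'$ and with no lattice. Fix positive
integers $\ell_1,\ldots,\ell_h$ and a one-parameter subgroup $\xi:\CC^*\to H$. If
$\xi(t)v=t^cv$, give the term $(z_i')^{-e}v$ the \emph{weight} $\ell_ie+c$. Let
$\Phi\neq0$ be a rational section of $\cW_2$, regular outside the $p_i'$. Expand it at
all the $p_i'$, keep only the terms whose weight is the largest one occurring in any of
these expansions, and replace $(z_i')^{-1}$ by $z_i$. The result is the \emph{initial
form}
$$
{\rm in}(\Phi)\ \in\ \bigoplus_{i=1}^hV[z_i,z_i^{-1}].
$$

\begin{lemma}\label{glue}
In this situation, let $\cD_1$ be a nonspecial datum on a curve $X_1$, and let
$\Lambda^1,\ldots,\Lambda^h$ be some of its lattices, at points $p_i$ with coordinates
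$z_i$. Suppose that the span of the initial forms contains $\bigoplus_i\Lambda^i$. Then
there is a nonspecial datum of genus $g(X_1)+g(X_2)+h-1$ whose degrees are the sums of
those of $\cD_1$ and $\cD_2$, and whose lattices are those of $\cD_2$ together with the
remaining lattices of $\cD_1$.
\end{lemma}

\begin{proof}
Let $\cW_1$ be the bundle on $X_1$ obtained by using only the remaining lattices.
Choose small discs around the $p_i$ and the $p_i'$, and replace each pair of discs by
the neck $z_iz_i'=t^{\ell_i}$. This gives a proper flat family $\mathcal X\to\Delta$
over a small disc. The surface $\mathcal X$ is normal, the divisor of $t$ is $X_1+X_2$,
and the fibers $\mathcal X_t$ with $t\ne0$ are smooth of the stated genus.

For $t\neq0$, glue the $H$-bundles along the necks so that a vector $v$ in the frame of
$X_2$ becomes $\xi(t)^{-1}v$ in the frame of $X_1$. The gluing is constant on each
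neck, so the degrees add. We obtain a datum on $\mathcal X_t$ with the required
lattices. Call its bundle $\cW(t)$.

These bundles extend to a coherent sheaf $\cW$ on $\mathcal X$. Away from the necks use
$\cW_1$ and $\cW_2$. On a neck use $\bigoplus_cV^{(c)}\otimes\str(cX_2)$ in the frame of
$X_1$, where $V^{(c)}$ is the $\xi$-eigenspace of weight $c$ and $X_2$ is regarded as a
Weil divisor.

Suppose that $H^1(\cW(t))\ne0$ for all $t\ne0$. By Serre duality and Grauert's theorems,
the direct image of $\mathcal Hom(\cW,\omega_{\mathcal X/\Delta})$ is coherent of
positive rank. So this sheaf has a nonzero global section. Divide the section by the
largest power of $t$ to which it vanishes along $X_1$, and call the result $\alpha$. It
restricts to a nonzero section $\alpha_0$ of $\cW_1^\vee\otimes\omega_{X_1}$ outside
the $p_i$. This section is meromorphic at $p_i$. Indeed, for $m\gg0$ the form
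$z_i^m\alpha$ has no pole along either branch of the neck, and so is holomorphic by
normality.

Take a small circle $|z_i|=\delta$ in each neck. For small $t\neq0$ these circles bound
a part of $\mathcal X_t$ that is identified with the complement in $X_2$ of discs
around the $p_i'$. For $\Phi$ as above, $\langle\alpha,\Phi\rangle$ is a holomorphic
one-form on that part. Hence
$$
\sum_i\oint_{|z_i|=\delta}
\big\langle\alpha,\ \xi(t)^{-1}\Phi(t^{\ell_i}/z_i)\big\rangle=0 .
$$
A term $(z_i')^{-e}v$ of weight $m$ appears here as $t^{-m}z_i^ev$. Multiply by $t$ to
the power of the largest weight, and let $t\to0$. We get
$$
\sum_i{\rm Res}_{p_i}\langle\alpha_0,{\rm in}(\Phi)_i\rangle=0 .
$$
By the hypothesis, $\langle\alpha_0,\Psi\rangle$ has residue zero at $p_i$ for each
$\Psi\in\Lambda^i$. Since $z_i\Lambda^i\subset\Lambda^i$, all these forms are
holomorphic at $p_i$. So $\alpha_0$ is a nonzero homomorphism from the bundle of
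$\cD_1$ to $\omega_{X_1}$. This is impossible, as $\cD_1$ is nonspecial.
\end{proof}

\subsection{The first datum}

\begin{proposition}\label{start}
For every $g_1\ge1$ there is a nonspecial datum of genus $g_1$ with the following
properties. The $E_i/E_{i-1}$ have the degrees prescribed by the type,
$$\deg A=\lceil k(a-\theta)\rceil+N+1+2g_1,$$ and the lattices are $J_{\psi_I}(K)$, one
for each $(\sigma,I)\in\Sigma$.
\end{proposition}

\begin{proof}
{\bf Step 1: the projective line.} Take the trivial $H$-bundle on $\proj^1$, with
affine coordinate $u$. At $\infty$, with $z=1/u$, place the lattice $\Lambda^\infty$
spanned by the spaces $z^eR_k^\nu$ with $e\ge-\nu-N-1$. The modified bundle is
$\bigoplus_\nu R_k^\nu\otimes\str(\lfloor\nu\rfloor+N+1)$. Its $H^1$ vanishes, and its
sections are the restrictions to $G$ of the elements of
$$
S={\rm span}\Big\{u^e\,p_{I_1}\cdots p_{I_k}\ :\ 0\le e\le\sum_j\psi_{I_j}+N+1\Big\}.
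$$

Fix distinct numbers $u_{\sigma,I}\in\CC$ for $(\sigma,I)\in\Sigma$. For smooth points
$x_{\sigma,I}$ of $G_t$, consider the map
\begin{equation}\label{ev}
S\,\longrightarrow\,\bigoplus_{(\sigma,I)\in\Sigma}\ \bigoplus_{0\le e<K\psi_I}
\str_{G_t}(k)\otimes\str_{G_t}/\mathfrak m_{x_{\sigma,I}}^{\lceil K-e/\psi_I\rceil}
\end{equation}
which takes the coefficient of $(u-u_{\sigma,I})^e$ and then its jet at $x_{\sigma,I}$.
We claim that it is surjective when $t=0$ and the $x_{\sigma,I}$ are general points of
$\proj_\sigma$.

The product $\prod_{I\in\sigma}p_I$ is nonzero at the general points of $\proj_\sigma$
and vanishes on every other component of $G_0$. Using its multiples, we may treat each
$\sigma$ separately. We then have the analogue of \eqref{ev} on $\proj_\sigma$, with
$\str(K)$ in place of $\str(k)$, and with source spanned by
$$
u^e\prod_{I\in\sigma}p_I^{\gamma_I},\qquad \sum_I\gamma_I=K,\qquad
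0\le e\le\sum_I\gamma_I\psi_I+N+1 .
$$
Its surjectivity is an open condition on the $N+1$ points of $\proj_\sigma$. So we may
take $x_{\sigma,I}$ to be the coordinate point where $p_I\ne0$. The monomial $p^\gamma$
has order $K-\gamma_I$ there. Hence the summand indexed by $(I,e)$ has as a basis the
$p^\gamma$ with $e<\gamma_I\psi_I$. The map is therefore the direct sum over $\gamma$ of
the maps
$$
\CC[u]_{\le\sum\gamma_I\psi_I+N+1}\,\longrightarrow\,
\bigoplus_{I\in\sigma}\CC[u]/(u-u_{\sigma,I})^{\lceil\gamma_I\psi_I\rceil}.
$$
These are surjective by Hermite interpolation, which proves the claim.

General points of $\proj_\sigma$ are smooth points of $G_0$, so they extend to local
sections of the family $G_t$. Along these sections the target of \eqref{ev} is a vector
bundle. Thus \eqref{ev} is surjective for small $t\neq0$. Rescaling the $p_I$ preserves
$S$, so \eqref{ev} is surjective for general points $x_{\sigma,I}$ of $G$. We take them
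in $\Omega$.

Frame the point $u_{\sigma,I}$ by the translation that makes $x_{\sigma,I}$ the origin.
Then the kernel of \eqref{ev} is defined by the lattices $J_{\psi_I}(K)$, and
surjectivity shows that these lattices and $\Lambda^\infty$ form a nonspecial datum on
$\proj^1$. All its degrees are zero.

{\bf Step 2: removing $\Lambda^\infty$.} On a curve $X_2$ of genus $g_1$, choose
semistable bundles $F_i$ of the prescribed ranks and degrees. They exist because
$g_1\ge1$. Put $E=\bigoplus F_i$, and take $A$ of the stated degree. Frame a point $p'$
compatibly with the direct sum.

The space $R_k^\nu$ is stable under block diagonal matrices, so it defines a summand
$\cV^\nu$ of $\cV$. The bundle $\cV^\nu\otimes A^{-1}$ is a direct summand of a sum of
tensor products of the $F_i$, all of slope $\nu-k(a-\theta)$. So $\cV^\nu$ is semistable
of slope at least $\nu+N+1+2g_1$. For $e\ge-\nu-N-1$, the bundle $\cV^\nu(ep')$ has
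slope at least $2g_1$, and is therefore globally generated. With $\ell_1=1$ and $\xi$
trivial, every nonzero element of $z^eR_k^\nu$ is thus an initial form. Apply Lemma
\ref{glue} to $\Lambda^\infty$.
\end{proof}

\subsection{Attaching a rational curve}

\begin{proposition}\label{rational}
Suppose that a nonspecial datum has lattices $J_{v_1}(T),\ldots,J_{v_h}(T)$. Let
$v_1',\ldots,v_s'$ be positive rational numbers with $\sum v_l'\le\sum v_i$. Then there
is a nonspecial datum with lattices $J_{v_1'}(T),\ldots,J_{v_s'}(T)$, in which the genus
is larger by $h-1$, the degree of $A$ is larger by $h+s$, and the other degrees are
unchanged.
\end{proposition}

\begin{proof}
On $X_2=\proj^1$ take $E$ trivial and $A=\str(h+s)$. Use the constant trivialization of
$E$ in all frames, and place the lattices $J_{v_l'}(T)$ at $s$ points. Put
$v=\sum v_i$. Then $\cW_2=\bigoplus_jV_j\otimes B_j$, where $B_j$ is a line bundle with
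$$
\deg B_j=h+s-\sum_l\lceil v_l'(T-j)_+\rceil\ \ge\ h-v(T-j)_+ .
$$
Choose $h$ further points $p_i'$. Take $\xi$ trivial, and take positive integers
$\ell_i$ proportional to $1/v_i$.

Fix $i$, a nonzero $P\in V_j$ and an integer $e\ge v_i(T-j)_+$. Put $e_i=e$, and put
$e_l=\lceil ev_l/v_i\rceil-1$ for $l\neq i$. Then $\ell_le_l<\ell_ie$ for $l\ne i$, and
$$
\deg B_j+\sum_le_l\ \ge\ h-v(T-j)_++ev/v_i-(h-1)\ >\ 0 .
$$
So $B_j(\sum_le_lp_l')$ has a section that does not vanish at $p_i'$. Its product with
$P$ has initial form $z_i^eP$ up to a scalar, with all other components zero. These
elements span $\bigoplus_iJ_{v_i}(T)$, so Lemma \ref{glue} applies.
\end{proof}

\subsection{Attaching an elliptic curve}

The next lemma is a surjective version of the interpolation on a triangle used for
Nagata's conjecture; compare \cite[Section 2]{T}.

\begin{lemma}\label{triangle}
Let $w_0,w_1>0$ and $\rho\ge1$. Put $w_0'=w_0/\rho$, $w_1'=\rho w_1$ and
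$\lambda=(\rho-\frac12)w_1/w_0$. For any real $c$ and $T>0$, the Laurent monomials
$u^iy^j$ with
\begin{equation}\label{tri}
j\ge0,\qquad |i-c-\lambda j|<\frac{T-w_1j}{2w_0}
\end{equation}
span the quotient of $\CC[[u-1,y-1]]$ by the ideal generated by the
$(u-1)^e(y-1)^j$ with $w_0'e+w_1'j\ge T-w_0'-w_1'$.
\end{lemma}

\begin{proof}
Filter the quotient by the powers of $y-1$. Its $j$-th graded piece, when nonzero, is
$\CC[[u-1]]/(u-1)^{n_j}$ with
$$
n_j=\Big\lceil\frac{T-w_1'(j+1)}{w_0'}-1\Big\rceil>0 .
$$

The region \eqref{tri} is a triangle with base $T/w_0$ and height $T/w_1$. By the choice
of $\lambda$ and because $\rho\ge1$, its projection to the $i$-axis has length $T/w_0'$.
Comparing areas, its longest vertical chord has length $T/w_1'$. The length of the
vertical chord is linear on each side of its maximum. So the abscissas at which it
exceeds $j+1$ form an interval of length $(T-w_1'(j+1))/w_0'$. This interval contains at
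least $n_j$ integers $i$.

Above each such $i$ the triangle has $j+1$ consecutive lattice points. Hence the span
of our monomials contains $u^iy^{j_0}(y-1)^j$ for some $j_0$. The class of this element
in the $j$-th graded piece is $u^i$. By the Vandermonde determinant, any $n_j$ distinct
powers of $u$ span $\CC[[u-1]]/(u-1)^{n_j}$.
\end{proof}

\begin{proposition}\label{elliptic}
Suppose that a nonspecial datum has the single lattice $J(w;T)$, with $T\le k$ and
$w_1,\ldots,w_N\ge1$. Let $\rho\ge1$ be rational and let $1\le l\le N$. Define $w'$ by
$w_0'=w_0/\rho$, $w_l'=\rho w_l$, and $w_i'=w_i$ otherwise. Then there is a nonspecial
datum with the single lattice $J(w';T-w_0'-w_l')$, in which the genus is larger by $1$,
the degree of $A$ is larger by $2$, and the other degrees are unchanged.
\end{proposition}

\begin{proof}
We may assume that $l=1$. Let $\lambda$ be as in Lemma \ref{triangle}, and put
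$T'=T-w_0'-w_1'$.

{\bf Step 1: theta functions.} For $0<q<1$ let $X_2=\CC^*/q^{\ZZ}$, and let $p'$ be the
image of $-q^{1/2}$. For integers $j\ge0$ and $m\ge1$, let $\mathcal H(j,m)$ be the space
of meromorphic functions $\phi$ on $\CC^*$ with $\phi(qu)=q^{\lambda j}\phi(u)$ whose
poles lie over $p'$ and have order at most $m$. These are the sections of a line bundle
of degree $m$ on $X_2$. So if $m\ge2$, one of them has a pole of order exactly $m$.

Put $c=\lambda j$. For an integer $i$ with $|i-c|<m/2$, consider
$$
\Theta(u)=\sum_{\nu\in i+m\ZZ}q^{((\nu-c)^2-(i-c)^2)/2m}\,u^\nu,\qquad
\vartheta(u)=\sum_{\nu\in\ZZ}q^{\nu^2/2}u^\nu .
$$
Shifting the index gives $\Theta(qu)=q^{c-m/2}u^{-m}\Theta(u)$ and
$\vartheta(qu)=q^{-1/2}u^{-1}\vartheta(u)$. The zeros of $\vartheta$ are simple and lie
over $p'$. Hence $\phi_{i,j,m}:=\Theta/\vartheta^m$ belongs to $\mathcal H(j,m)$. In
$\Theta$, the exponent of $q$ is positive for every $\nu\ne i$. Therefore
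\begin{equation}\label{limit}
\phi_{i,j,m}(u)\longrightarrow u^i\quad\text{as } q\to0,\ \text{ uniformly near } u=1 .
\end{equation}

{\bf Step 2: the datum on $X_2$.} Let $E_\bullet$ be the flat filtered bundle whose
monodromy is the homothety of ratio $q^\lambda$. Its graded pieces have degree zero.
Let $A=\str(2p')$. If $P\in V_j$ and $\phi\in\mathcal H(j,m)$, then $\phi P$ is a section
of $\cV$ outside $p'$. Frame $p'$ by a coordinate $z'$, the flat trivialization of $E$,
and the generator $(z')^{-2}$ of $A$. The expansion of $\phi P$ then involves only terms
$(z')^{-e}P$ with $e\le m-2$.

Write $\bar y=(y_2,\ldots,y_N)$. For $\gamma=(\gamma_2,\ldots,\gamma_N)$ put
$T_\gamma=T-\sum_{i\ge2}w_i\gamma_i$. At the point $u=1$ use the coordinate $u-1$ and
the flat trivialization, translated so that $y=(1,0,\ldots,0)$ becomes the origin.
Place the lattice $J(w';T')$ there. A section $\Phi(u,y)$ of $\cV$ then belongs to
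$\cW_2$ exactly when it lies in the ideal
$$
\mathfrak a=\big((u-1)^e(y_1-1)^j\,\bar y^\gamma\ :\
w_0'e+w_1'j\ge T_\gamma-w_0'-w_1'\big).
$$

For each of the finitely many $\gamma$ with $T_\gamma>0$, consider the functions
\begin{equation}\label{corr}
\phi_{i,\,j+|\gamma|,\,m}(u)\,y_1^j\,\bar y^\gamma,\qquad
m=\lceil(T_\gamma-w_1j)/w_0\rceil ,
\end{equation}
where $(i,j)$ satisfies \eqref{tri} with $T_\gamma$ in place of $T$ and with
$c=\lambda|\gamma|$. They have three properties.
\begin{enumerate}
\item[(a)] They are sections of $\cV$ outside $p'$. Indeed $j+|\gamma|<T\le k$, because
$w_1,\ldots,w_N\ge1$, so $y_1^j\bar y^\gamma\in V$ by \eqref{low}.
\item[(b)] Every term $(z')^{-e}y_1^j\bar y^\gamma$ of their expansions at $p'$ satisfies
$w_0e+w_1j<T_\gamma$, because $e\le m-2$.
\item[(c)] For small $q$ they span $\CC[[u-1,y_1-1]]\,\bar y^\gamma$ modulo
$\mathfrak a$. This follows from Lemma \ref{triangle} and \eqref{limit}.
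\end{enumerate}
Fix $q$ so that (c) holds for all these $\gamma$.

{\bf Step 3: initial forms.} Choose positive integers $\ell_1,\ell$ with
$\ell_1/\ell=w_0/w_1$, and let $\xi(t)$ be the homothety of ratio $t^\ell$. Then
$(z')^{-e}y^\beta$ has weight $\ell_1e+\ell|\beta|$.

Since $V$ is graded, $J(w;T)$ is spanned by its elements $z^eP$ with $P\in V$ nonzero
and homogeneous. Take such an element, and choose $\phi\in\mathcal H(\deg P,e+2)$ with
leading term $(z')^{-e-2}$. The section $\phi P$ of $\cV$ has initial form $z^eP$. We
correct it so that it lies in $\mathfrak a$.

Let $y_1^{\beta_1}\bar y^\gamma$ be a monomial of $P$, so that
$w_0e+w_1\beta_1\ge T_\gamma$. If $T_\gamma\le0$, then
$\phi\, y_1^{\beta_1}\bar y^\gamma$ already lies in $\mathfrak a$. Otherwise, by (c), it is
congruent modulo $\mathfrak a$ to a linear combination of the functions \eqref{corr}
with the same $\gamma$. By (b), all terms of this combination have weight less than
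$\ell_1e+\ell\deg P$. Subtract these combinations from $\phi P$, each multiplied by the
coefficient of its monomial in $P$. By (a), the result is a section of $\cW_2$ outside
$p'$, and its initial form is still $z^eP$. So Lemma \ref{glue} applies.
\end{proof}

\section{Seshadri constants}\label{se4}

\subsection{Arbitrary bundles}

Let $E$ be a bundle that is not semistable, on any curve $X$. Choose
$0<j_1<\cdots<j_l<d$, and put $r_i=\rank(E/E_{j_i})$. Let ${\rm Fl}(E)$ be the bundle of
flags of successive quotients of ranks $r_1>\cdots>r_l$. Let $\pi_i$ be its projection
to the Grassmann bundle of rank $r_i$ quotients, and put $\cM_i=\pi_i^*\cM$. The nef
cone of ${\rm Fl}(E)$ is spanned by $\cL$ and the $\cM_i$ \cite[Theorem 5.1]{BP}. The
quotients $E/E_{j_i}$ define a section $\Gamma\subset{\rm Fl}(E)$. The setting of
\cite{BHNN} is the case $l=1$.

\begin{theorem}\label{main1}
Let $L=a\cL+\sum_ib_i\cM_i$ be a nef class on ${\rm Fl}(E)$, and put $b=\min_ib_i$. Then
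$$
\varepsilon(L,x)=
\begin{cases}
b&\text{if } x\notin\Gamma,\\
\min\{a,b\}&\text{if } x\in\Gamma .
\end{cases}
$$
\end{theorem}

\begin{proof}
Let $C\ne\Gamma$ be an irreducible curve through $x$, with normalization $\varphi$. For
some $i$, the map $\pi_i\varphi$ is nonconstant and its image is not $\pi_i(\Gamma)$. By
Proposition \ref{mult} and the nefness of the generators,
$$
L\cdot C\ \ge\ b_i\,\cM_i\cdot C\ \ge\ b\,m_{\pi_i(x)}(\pi_i\varphi)\ \ge\
b\,m_x(\varphi)\ =\ b\mult_xC .
$$
Moving only the $i$-th member of the flag $x$ in a pencil gives a smooth curve through
$x$ of degree $b_i$. So the least ratio among the curves other than $\Gamma$ is $b$.
Finally, $\Gamma$ is smooth and $L\cdot\Gamma=a$.
\end{proof}

The same argument gives the general value for many other ranks $r$.

\begin{proposition}\label{anyr}
Let $E$ and $r$ be such that $\lceil\theta\rceil<\zeta$. There is a dense open subset
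of $\gr$ on which $\varepsilon(a\cL+b\cM,x)=b$ for all $a,b\ge0$.
\end{proposition}

\begin{proof}
The first term $U$ of the Harder--Narasimhan filtration of $\bigwedge^rE$ is semistable
of slope $\zeta$. Let $x$ be a point where $f^*U\to\str(1)$ is nonzero. Lemma
\ref{hecke} with $c=\lceil\theta\rceil$ gives $\cM\cdot C\ge\mult_xC$ for every
irreducible curve $C$ through $x$ that dominates $X$. Curves in the fiber satisfy the
same inequality, with equality for lines.
\end{proof}

\subsection{Very general bundles}

Fix $g\ge2$ and a type. Let $\mathcal S$ be the stack of pairs $(X,E_\bullet)$, where $X$
has genus $g$ and the $E_i/E_{i-1}$ are vector bundles with the ranks and degrees
prescribed by the type. It is smooth and irreducible. Indeed, the stack of curves and
the stacks of bundles of fixed rank and degree are so, and extensions form vector
bundle stacks over them. The pairs $(X,E)$ of the given type form the nonempty open
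substack of $\mathcal S$ where the $E_i/E_{i-1}$ are semistable. A property holds for a
\emph{very general} pair if it holds outside countably many proper closed substacks.

\begin{proposition}\label{lower}
Let $a>0$ and $0<\eta\le1$ be rational, and let $s\ge1$. Suppose that there is a subset
$\Sigma'\subset\Sigma$ with $h$ elements such that
$$
\sum_{(\sigma,I)\in\Sigma'}\psi_I\ \ge\ s\,\eta^{N+1}.
$$
Assume that $g\ge h+N$, or that $\eta=1$ and $g\ge h$. Then for very general $(X,E)$ and
very general $x_1,\ldots,x_s\in\gr$, we have
$\varepsilon(a\cL+\cM,x_1,\ldots,x_s)\ge\eta$.
\end{proposition}

\begin{proof}
Put $L=a\cL+\cM$ and $\rho=1/\eta$. Let $k$ be large. Below, $O(1)$ denotes quantities
bounded independently of $k$.

Apply Proposition \ref{start} with $g_1=g-h+1-N$ if $\eta<1$, and with $g_1=g-h+1$ if
$\eta=1$. Discard the lattices not indexed by $\Sigma'$. This enlarges the bundle by a
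sheaf of finite length, so the datum stays nonspecial. Proposition \ref{rational}
replaces the remaining $h$ lattices by the single lattice
$$
J_{s\eta^{N+1}}(K)=J(\rho^{N+1}/s,1,\ldots,1;K).
$$
If $\eta<1$, apply Proposition \ref{elliptic} for $l=1,\ldots,N$ in turn. In both cases
the genus is now $g$, and the lattice is
$$
J(\rho/s,\rho,\ldots,\rho;\,k-O(1))=J_s(T),\qquad T=\eta k-O(1),\quad T\le k .
$$
Finally, Proposition \ref{rational} replaces $J_s(T)$ by $s$ copies of $J_1(T)$ without
changing the genus.

We have obtained a point $(X,E_\bullet)$ of $\mathcal S$, a line bundle $A$ of degree
$k(a-\theta)+O(1)$, and a subsheaf $\cW\subset\cV$ with $H^1(\cW)=0$. Let
$x_1,\ldots,x_s\in\gr$ be the points $z=y=0$ of the $s$ frames. By \eqref{low},
$\cV/\cW$ is the sum of the spaces $\str/\mathfrak m_{x_i}^{\lceil T\rceil}$. Hence
$H^1(\cV)=0$, and the sections of $\str(k)\otimes f^*A$ generate the jets of order
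$m_k=\lceil T\rceil-1$ at all the $x_i$ simultaneously.

Together these two conditions are open on the stack of tuples
$(X,E_\bullet,A,x_1,\ldots,x_s)$, which is smooth over $\mathcal S$. So for every pair in
a dense open substack of $\mathcal S$, they hold for some $A$ of this degree and for
general $x_1,\ldots,x_s$. For a very general pair and very general points, they hold for
all large $k$.

Let $C$ be an irreducible curve through one of the points, say $x_1$. There is a section
with multiplicity at least $m_k$ at every $x_i$ whose leading form at $x_1$ does not
vanish on the tangent cone of $C$. It does not vanish on $C$, so
$$
\big(kL+O(1)\cL\big)\cdot C\ \ge\ m_k\sum_i\mult_{x_i}C .
$$
Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{theorem}\label{main2}
Let $1\le r<n$ and $g\ge(N+1)D+N$. Fix any Harder--Narasimhan type of rank $n$, and let
$(X,E)$ be a very general pair of genus $g$ and of that type. Then for every ample line
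bundle $L\equiv a\cL+b\cM$ on $\gr$ and every $s\ge1$,
$$
\varepsilon(L,s)=\min\Big\{\,b,\ \big(L^{N+1}/s\big)^{1/(N+1)}\Big\},
$$
where $L^{N+1}=(N+1)D\,b^N\big(a+b(r\mu(E)-\theta)\big)$. This value is attained at very
general $s$-tuples of points.
\end{theorem}

\begin{proof}
A line in a fiber through one of the points gives the upper bound $b$. The other upper
bound is the volume bound.

For the lower bound, scale $L$ so that $b=1$. Then $a$ is a positive rational number.
Let $\eta>0$ be a rational number that does not exceed the stated minimum. By Lemma
\ref{volume}, the hypothesis of Proposition \ref{lower} holds with $\Sigma'=\Sigma$ and
$h=(N+1)D$. There are only countably many triples $(a,s,\eta)$, so for a very general
pair and very general points its conclusion holds for all of them. Let $\eta$ tend to
the minimum.
\end{proof}

For unstable types and one point, a much smaller genus is enough.

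\begin{corollary}\label{unstable}
Let $2\le r\le n-2$ and $g\ge\binom n2$. Let $(X,E)$ be very general of genus $g$ and of
any type with $d\ge2$. Then $\varepsilon(L,1)=b$ for every ample line bundle
$L\equiv a\cL+b\cM$ on $\gr$.
\end{corollary}

\begin{proof}
Scale so that $b=1$, and put $h=\binom n2$. The function
$\Pi(j)=\mu_1+\cdots+\mu_j-j\mu(E)$ is concave and vanishes at $0$ and $n$. At
$j=\rank E_1$ its value is a positive multiple of $1/n$. As $2\le n-r\le n-2$, concavity
gives
$$
r\mu(E)-\theta=\Pi(n-r)\ \ge\ \frac2{n-1}\cdot\frac1n=\frac1h .
$$
By Lemma \ref{volume}, the average of $\psi_I$ over $\Sigma$ is therefore at least
$1/h$. Every $I$ lies in a maximal chain, so $\Sigma$ has at least $\binom nr\ge h$
elements. The $h$ largest values of $\psi_I$ on $\Sigma$ thus have sum at least $1$.
Apply Proposition \ref{lower} with $s=\eta=1$.
\end{proof}

\section{Remarks and Examples}\label{se5}

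\begin{remark}\label{sharp}
Theorem \ref{main2} needs both a general bundle and some lower bound on the genus. If
$E$ is trivial, the constant sections give $\varepsilon(L,1)\le a$. This contradicts
\eqref{i2} when $a/b$ is small, and it also rules out genus zero.

In genus one, a general semistable bundle of degree zero is a direct sum of line bundles
of degree zero. Its structure group is the diagonal torus. So a general point of $\gr$
lies on a bundle $Z$ of torus orbit closures, with $\dim Z=n$. Deforming the line
bundles to trivial ones shows that $\cM^n\cdot Z=0$. The volume bound on $Z$ gives
$\varepsilon(a\cL+\cM,1)=O(a^{1/n})$ as $a\to0$. If $2\le r\le n-2$, then $n<N+1$, so
\eqref{i2} fails.

It is natural to ask whether Theorem \ref{main2} holds for every $g\ge2$. Our proof does
not give this, since it uses one node for each element of $\Sigma$.
\end{remark}

\begin{example}
Let $X$ have positive genus. Take $E=F\oplus\str_X$, with $F$ stable of rank $3$ and
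degree $1$, and take $r=1$. No term of the Harder--Narasimhan filtration has rank one,
and the gap between the two slopes is only $1/3$. So neither theorem of \cite{BHNN}
applies. Theorem \ref{main1} gives \eqref{i1} at every point. Here $\cM^4=1$, so the
value $\varepsilon(\cM,x)=1$ for $x\notin\Gamma$ equals the volume bound.
\end{example}

\begin{example}
Let $n=4$ and $r=2$, so that $N=4$ and $D=2$. Let $(X,E)$ be very general, with
$g\ge14$ and $E$ semistable of degree zero. Then $\cM=[\str(1)]$, and
$$
\varepsilon(a\cL+b\cM,s)=\min\Big\{b,\ \sqrt[5]{10\,ab^4/s}\Big\}.
$$
In particular $\varepsilon(L,1)=b$ if and only if $b\le10a$. For $L=\cL+11\cM$ we get
the irrational value $\varepsilon(L,1)=\sqrt[5]{10\cdot11^4}$.
\end{example}

\begin{example}
Let $n=4$ and $r=1$, and take the type $(0,-\frac13,-\frac13,-\frac13)$. Then $N=3$,
$D=1$ and $\theta=-\frac13$. For very general $(X,E)$ with $g\ge7$,
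$$
\varepsilon(a\cL+b\cM,1)=\min\Big\{b,\ \sqrt[4]{4ab^3+b^4/3}\Big\}.
$$
This is less than $b$ when $b>6a$. So the equality $\varepsilon(L,1)=b$ of \cite{BHNN}
does not hold for all unstable bundles and all $r$, and the case $r=1$ cannot be added
to Corollary \ref{unstable}.
\end{example}

\end{document}
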